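\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newcommand{\topic}[1]{\medskip\noindent{\bf #1:}}
\newcommand{\e}{\epsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Approximating the Disconnection Probability of a Network\\ in Deterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study networks whose links fail independently, and ask for the probability that the network becomes disconnected. This is the all-terminal unreliability problem. It is \#P-hard for every fixed failure probability $p\in(0,1)$. Karger gave a fully polynomial randomized approximation scheme in 1995, together with a deterministic scheme for graphs in which every cut is very unlikely to fail. We obtain a deterministic FPTAS (Fully Polynomial Time Approximation Scheme) on all graphs, for every fixed $p<1$. The links may also have different failure probabilities, provided that each is at most $p$. As far as we know, this is the first deterministic FPTAS for the problem that makes no assumption on the graph.
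\end{abstract}

\section{Introduction}

\topic{Background}
Links in communication, power and transport networks break at random, and the chance that such a network falls apart is a basic measure of its quality~\cite{colbourn}. Reliability problems were among the first problems shown to be \#P-hard~\cite{valiant,pb}. Karger~\cite{karger99} showed that randomness helps: the disconnection probability can be approximated to any relative error in randomized polynomial time. His algorithm has two cases. If all cuts are very unlikely to fail, it enumerates the nearly minimum cuts, and he also gave a deterministic version of this case. Otherwise, it simulates the failures and counts how often the graph is disconnected. This second case is the simpler one, but it is the one that has resisted derandomization.

\topic{The Failure Model}
We are given an undirected multigraph $G=(V,E)$ with $n$ vertices and $m$ edges, and a rational number $q_e$ for each edge $e$. Edge $e$ {\em fails} with probability $q_e$, independently of the other edges. Throughout the paper we fix a constant $p<1$ and assume that $0\le q_e\le p$ for all $e$. Nothing is assumed about degrees, connectivity or expansion.

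\topic{Problem Formulation}
The {\em reliability} $R(G)$ is the probability that the surviving edges connect $V$:
$$
R(G)=\sum_{F\subseteq E:\ G-F\text{ connected}}\ \prod_{e\in F}q_e\prod_{e\notin F}(1-q_e).
$$
The {\em unreliability} is $U(G)=1-R(G)$. Our goal is to approximate $U(G)$ without using random bits.

\subsection{Our Contributions}

An {\em FPTAS} for $U$ is a deterministic algorithm that, given $G$ and $\e\in(0,1)$, outputs a number in $(1\pm\e)U(G)$ in time polynomial in the input length $|G|$ and in $1/\e$. Table~\ref{tab:result} compares our results with earlier ones.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Problem & Randomized & Deterministic\\\hline
$U$, relative error, edge connectivity $\ge C\log n$ & \cite{karger99} & \cite{karger99}; see also \S\ref{sec:high}\\\hline
$U$, relative error, all graphs & \cite{karger99} & FPTAS (\S\ref{sec:final})\\\hline
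$R$, additive error, all graphs & simulation & $\poly(|G|,1/\e)$ (\S\ref{sec:final})\\\hline
$R$, relative error, all graphs & \cite{gj} & $\poly(|G|,1/\e,1/R)$ (\S\ref{sec:final})\\\hline
\end{tabular}
\caption{Approximation schemes when all failure probabilities are at most a constant $p<1$.}
\label{tab:result}
\end{table}

\begin{enumerate}
\item Unreliability: Our main result is an FPTAS for $U(G)$ on all graphs (Theorem~\ref{thm:main}). For $q_e=1/2$, it is an FPTAS for counting disconnected spanning subgraphs.
\item Reliability: The main step is to compute $R(G)$ within additive error $\e$ in time $\poly(|G|,1/\e)$ (Theorem~\ref{thm:add}). Up to a polynomial, this matches the guarantee of simulation.
\end{enumerate}
The degree of the polynomial depends on $p$ and is very large. We do not obtain an FPTAS when the failure probabilities may tend to $1$ as the graph grows.

\topic{Our techniques}
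Let $L$ be about $\log(m/\e)$. A graph with $O(L)$ edges can be solved by brute force. Deletion and contraction would lead us to such graphs, but they double the number of instances with every edge. We use a very unbalanced recursion instead. For a graph with about $NL$ edges, we find smaller graphs $G_i$ with
$$
R(G)\approx a_0R(G_0)+\sum_{i\ge1}a_iR(G_i),\qquad 0\le a_0\le1,\qquad \sum_{i\ge1}|a_i|^{1-\gamma}\le N^{-1-\gamma},
$$
where $\gamma>0$ is a constant. The bounds $N^{-1-\gamma}$ add up to $O(L)$ along any branch. It follows that only $2^{O(L)}$ nodes of the recursion tree matter.

To find such an identity, we may assume that $R(G)>2^{-L}$. Then most edges lie in well connected pieces that have few links to the rest of the graph. There are two cases. In the first, all likely failures through some edge merely cut off a small set. Contracting this edge changes $R$ by a computable factor, up to small corrections. In the second, the graph contains a small subgraph with a much smaller boundary, such as a stretch of a long thick path. We delete and contract some edges of this subgraph, and slightly change the probabilities of a few others, so that the first order effects cancel. An uncrossing argument (Lemma~\ref{lm:except}) shows that the second order effects are small.

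\subsection{Related Work}

Exact computation is \#P-hard for every fixed rational failure probability in $(0,1)$~\cite{pb,jvw}. The running time of Karger's randomized scheme has been improved many times (see e.g.\ \cite{hs,karger20}), and Cen, Li and Panigrahi~\cite{clp} reached almost linear time. Guo and Jerrum~\cite{gj} gave a randomized scheme for $R(G)$, and Feng, Fu and Guo~\cite{ffg} gave one for two-terminal reliability.

The closest deterministic result is that of Karger~\cite{karger99}. It uses truncated inclusion--exclusion, and requires that every cut fail with probability at most $n^{-2-\Omega(1)}$. For a fixed failure probability, this means that the edge connectivity is at least a sufficiently large multiple of $\log n$. Disconnection can also be written as a DNF formula over the cuts, but deterministic DNF counting~\cite{gmr} is not known to be fully polynomial. Cluster expansions give deterministic schemes for the related low temperature Potts model on expanders~\cite{jkp,cdf}. Yin and Zhang~\cite{yz} recently removed the degree bound from several deterministic schemes for spin systems in their uniqueness regimes.

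We use a number of known ideas. Counting cuts through a tree packing is due to Karger~\cite{karger00}. Our decomposition combines sublinear expansion~\cite{ks} with splitting along small balanced cuts~\cite{kt}. Random contraction has been used to bound cutsets under isoperimetric assumptions; see Hartarsky, Severo and Teixeira~\cite{hst} and the work cited there. Lemma~\ref{lm:bonds} is a bound of this kind, and its last step is the standard induction for polymer models~\cite{kp}. Lemma~\ref{lm:cover} refines the enumeration of important separators~\cite{marx}. Section~\ref{sec:module} is an approximate analogue of protrusion replacement~\cite{meta}, and its rounding step uses~\cite{bf,ak}.

\subsection{Preliminaries}

Logarithms are to base $2$, and hidden constants depend only on $p$. Running times omit factors polynomial in the input length. We discard loops whenever they appear. We write $G/xy$ for $G$ with the vertices $x$ and $y$ identified.

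We may assume that $p\ge1/2$. We contract each edge with $q_e=0$. We replace each edge with $0<q_e<1/4$ by parallel edges whose probabilities lie in $[1/4,1/2]$ and have product $q_e$. This takes polynomial time, and afterwards $q_e\in[1/4,p]$. Our algorithm changes some probabilities, but keeps them in $[1/8,(1+p)/2]$. The {\em weight} of an edge is $c(e)=-\log q_e$. Hence there is a rational constant $w\in(0,1]$ with
$$
w\le c(e)\le 3\qquad\text{for all }e.
$$
All edges of a set $F$ fail with probability $2^{-c(F)}$, where $c(F)=\sum_{e\in F}c(e)$.

For a vertex set $S$, let $\partial S$ be the set of edges with exactly one end in $S$, and let $\vol(S)$ be the sum of the degrees in $G$ of its vertices. For a vertex partition $P$ with $|P|$ parts, let $\partial P$ be the set of edges between different parts. We abbreviate $c(\partial S)$ and $c(\partial P)$ to $c(S)$ and $c(P)$. A subscript, as in $\partial_HS$, specifies the graph. A {\em bond} of a connected graph is a minimal nonempty cut, that is, a cut with two connected sides.

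\begin{lemma}[Tree Packing~\cite{nw,tutte,edmonds}]
\label{lm:trees}
Every $2h$-edge-connected graph has $h$ edge-disjoint spanning trees, and they can be found in polynomial time.
\end{lemma}

A set of $t$ edges meets one of these trees in at most $t/h$ edges. A cut is determined by its intersection with a spanning tree. Moreover, if $\partial S$ contains $j$ edges of a spanning tree, then $S$ is a union of at most $j+1$ intervals of a depth-first order of that tree, because each subtree is an interval.

\section{Highly Connected Graphs}
\label{sec:high}

We begin with graphs whose connectivity is large compared with the logarithm of their size. The argument is a form of Karger's inclusion--exclusion. We later apply it to small subgraphs of a general graph. Let $\nu(P)$ be the probability that the components formed by the surviving edges are exactly the parts of $P$.

\begin{lemma}
\label{lm:high}
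Consider a graph with at most $n$ vertices, $n\ge2$, and arbitrary failure probabilities in $[0,1]$. Suppose we are given $h\ge1$ edge-disjoint spanning trees whose edges have weight at least $w$, and that $2hn^3\le2^{wh/4}$. Then for every integer $y\ge0$:
\begin{enumerate}
\item $\sum_{|P|\ge2}|P|!\,2^{-c(P)/4}\le1$, and hence $\sum_{c(P)>y}|P|!\,2^{-c(P)}\le2^{-3y/4}$.
\item At most $2hn^{2y/(wh)}$ partitions have $c(P)\le y$, and each has at most $y/(wh)+1$ parts.
\item In time $n^{O(y/(wh))}\le2^{O(y)}$ we can list these partitions and compute a vector $\tilde\nu$ with $\|\tilde\nu-\nu\|_1\le2^{-3y/4}$ and $\sum_Q|\tilde\nu(Q)|^{1/2}\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a partition $P$, let $j$ be the least number of edges that $\partial P$ shares with one of the trees. Then $c(P)\ge whj$, and $P$ is obtained by deleting $j$ edges from that tree and grouping the $j+1$ components. So at most $hn^j(j+1)!\le hn^{2j}$ partitions have a given $j$, and each has $|P|!\le(j+1)!\le n^j$. This proves item 2 and gives the list. The first sum in item 1 is at most $h\sum_{j\ge1}(2h)^{-j}\le1$.

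Write $Q\preceq P$ if $Q$ refines $P$. We have $2^{-c(P)}=\sum_{Q\preceq P}\nu(Q)$. By M\"obius inversion in the partition lattice,
$$
\nu(Q)=\sum_{P\preceq Q}\mu(P,Q)\,2^{-c(P)}.
$$
Here $|\mu(P,Q)|=\prod_i(n_i-1)!$, where the $i$th part of $Q$ contains $n_i$ parts of $P$. Counting permutations by their cycles gives $\sum_Q|\mu(P,Q)|=|P|!$. We define $\tilde\nu$ by keeping the terms with $c(P)\le y$. Both bounds on $\tilde\nu$ now follow from item 1.
\end{proof}

Suppose $G$ has edge connectivity $\Lambda\ge C\log n$, where $C$ is a large constant. Then Lemma~\ref{lm:high} applies with $h=\lfloor\Lambda/2\rfloor$. Since $U(G)\ge4^{-\Lambda}$, it suffices to take $y=4\Lambda+2\lceil\log(1/\e)\rceil$ and output $1-\tilde\nu(\{V\})$. The time is $n^{O(y/(wh))}=(n/\e)^{O(1)}$.

\begin{theorem}
\label{thm:high}
There is a constant $C$ such that $U(G)$ has an FPTAS on graphs with $q_e\in[1/4,p]$ and edge connectivity at least $C\log n$.
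\end{theorem}

\section{Decomposing a General Graph}
\label{sec:decomp}

Fix an integer $L$ with $m+1\le2^{L/4}$. The {\em level} of a graph with $m$ edges is $k=\lfloor\log(m/L)\rfloor$. We put $N=2^k$, so that $NL\le m<2NL$ and $k\le L/4$. We use the constants
$$
\delta=w/4000,\qquad\theta=\delta w/4,\qquad\eta,\qquad\gamma=\eta/20,\qquad k_0 .
$$
Here $\eta\in(0,\delta/3]$ is a sufficiently small rational, chosen in terms of $w$. The integer $k_0$ is chosen last and is sufficiently large. For $k\ge k_0$, let
$$
\lambda=4\lfloor k/600\rfloor,\qquad K=\lceil2k/w\rceil,\qquad s=2^{\lfloor\eta k\rfloor}.
$$
Then $k/200\le\lambda\le k/150$ and $w\lambda\ge20\delta k$. In particular, {\em Lemma~\ref{lm:high} applies with $n=10Ks$ and $h=\lambda/4$}. A cut or a partition is {\em light} if its weight is at most $2k$. It then has at most $K$ edges.

Each edge is flagged as {\em used} or {\em unused}. The flags limit how often its probability is changed.

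\begin{definition}
\label{def:red}
A {\em reduction} of $G$ is a list of pairs $(a_i,G_i)$, $i\ge0$, with the following properties.
\begin{enumerate}
\item[P1.] $|R(G)-\sum_ia_iR(G_i)|\le2^{-L}$.
\item[P2.] $0\le a_0\le1$, $\ \sum_{i\ge1}|a_i|\le N^{-1-\eta/3}$, and $\sum_{i\ge1}|a_i|^{1/2}\le N$.
\item[P3.] Each $G_i$ has fewer edges than $G$. It arises by deleting edges and vertices, identifying vertices, and changing the probabilities of some unused edges by at most $2/k^2$ each. The changed edges become used, and at least $100$ edges disappear for each of them.
\end{enumerate}
\end{definition}

In Sections~\ref{sec:decomp}--\ref{sec:module}, we assume that $G$ is connected, that $k\ge k_0$, and that at most $m/100$ edges are used. We show how to compute a reduction in time $2^{O(L)}$. If we discover that $R(G)\le2^{-L}$, we {\em stop} and return the reduction consisting of $a_0=0$ and a one-vertex graph. The next lemma gives one way to discover this.

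\begin{lemma}
\label{lm:stop}
If $G$ has $r\ge mN^{-1/4}$ disjoint nonempty vertex sets $S$ with $\sum_S|\partial S|\le12\lambda r$, then $R(G)\le2^{-L}$.
\end{lemma}

\begin{proof}
At least half of the sets have $|\partial S|\le24\lambda$, and so $c(S)\le72\lambda\le k/2$. Among them we greedily choose at least $r/(48\lambda+2)$ sets with disjoint boundaries. These boundaries fail independently. Therefore $R(G)\le\exp(-N^{-1/2}r/(48\lambda+2))\le2^{-L}$.
\end{proof}

\subsection{Finding the Pieces}

List the vertices in a depth-first order of a spanning tree of $G$, repeating each vertex as often as its degree. Put a {\em mark} on every $s$th entry, and define
$$
f(S)=|\partial S|+\text{the number of marks on vertices of }S .
$$
This is the cut function of a graph with one additional vertex, which is joined to the marks. Hence
\begin{equation}
\label{eq:uncross}
f(S)+f(S')\ge f(S\cap S')+f(S\cup S'),\qquad f(S)+f(S')\ge f(S\setminus S')+f(S'\setminus S).
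\end{equation}
Also $f(S)\ge1$ for nonempty $S$. We call $S$ a {\em cell} if $f(S)\le4K$. A cell consists of at most $4K+1$ intervals of the list and carries at most $4K$ marks. So {\em every cell has volume at most $9Ks$}.

We partition $G$ into induced subgraphs, called {\em pieces}. For a piece $H$ and $S\subseteq V(H)$, let $t_H(S)=f(S)-|\partial_HS|$. This counts the marks on $S$ and the edges from $S$ to other pieces. A vertex $v$ with $t_H(\{v\})>0$ is a {\em terminal}. Let
$$
\psi_j=\lambda+\min\Bigl\{\frac{2^j}{s(j+1)^2},\ \frac L\eta\Bigr\}.
$$

\begin{algorithm}[h]
\caption{Constructing the pieces}
\label{alg:pieces}
Start with the single piece $G$. Split a piece $H$ into $S\neq\emptyset$ and $V(H)\setminus S$ as long as one of the following rules applies.\\
Rule 1: $\vol(S)\le\vol(H)/2$ and $|\partial_HS|<\psi_j$, where $j=\lfloor\log\vol(S)\rfloor$.\\
Rule 2: $|\partial_HS|\le K$, $t_H(S)>3K$ and $t_H(V(H)\setminus S)>3K$.
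\end{algorithm}

\begin{lemma}
\label{lm:pieces}
Algorithm~\ref{alg:pieces} runs in time $2^{O(L)}$. Afterwards, either we can stop, or the following properties hold.
\begin{enumerate}
\item[Q1.] At most $28m/s$ edges join different pieces, and there are at most $58m/s$ terminals.
\item[Q2.] In each piece $H$, every $S$ with $0<\vol(S)\le\vol(H)/2$ has $|\partial_HS|\ge\psi_{\lfloor\log\vol(S)\rfloor}\ge\lambda$.
\item[Q3.] Every light cut of a piece has a side that is a cell.
\end{enumerate}
Moreover, all cuts of a piece with $O(L)$ edges can be listed in time $2^{O(L)}$.
\end{lemma}

\begin{proof}
If a piece has a cut with fewer than $\lambda$ edges, a minimum cut computation finds it, and Rule 1 applies. Otherwise the piece has $\lambda/2$ disjoint spanning trees. We can then list its cuts with at most $t=O(L)$ edges by trying at most
$$
\lambda\sum_{i\le2t/\lambda}\binom mi\le\lambda N^{2t/\lambda}(1+1/N)^m=2^{O(L)}
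$$
sets of tree edges. Both rules involve only such cuts. Q2 and Q3 hold because no rule applies at the end.

Let $r$ be the final number of pieces, and let $x_1,x_2$ be the numbers of edges cut by the two rules. Rule 1 cuts at most $\lambda+\vol(S)/(s(j+1)^2)$ edges. A vertex belongs to the set $S$ of this rule at most once for each $j$. Thus $x_1\le\lambda r+4m/s$.

The potential $\sum_H\max\{f(H)-3K,0\}$ is initially at most $2m/s$. A split that cuts $x$ edges raises it by at most $2x$. Under Rule 2 it changes by exactly $2x-3K\le-x$. Hence $x_2\le2m/s+2x_1$, and $x_1+x_2\le3\lambda r+14m/s$.

If $3\lambda r\ge14m/s$, the pieces satisfy the hypothesis of Lemma~\ref{lm:stop}, and we stop. Otherwise $x_1+x_2\le28m/s$. Each terminal is an end of one of these edges or carries a mark, so Q1 follows.
\end{proof}

\subsection{Counting Bonds}

In this subsection, boundaries are taken inside a piece $H$. The bounds below do not depend on the size of $H$.

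\begin{lemma}
\label{lm:bonds}
For every edge $e$ of $H$, we have $\sum_{C}2^{-\theta|C|}\le1$, where $C$ ranges over the bonds of $H$ that contain $e$.
\end{lemma}

\begin{proof}
Let $\Psi=\sum_{0\le j\le\log(2m)}1/\psi_j$. Splitting the sum at $j=2\eta k$, we get
$$
\Psi\le\frac{2\eta k+1}{\lambda}+\sum_{j>2\eta k}\frac{s(j+1)^2}{2^j}+\frac{\eta(L/4+2)}{L}\le402\eta\le\frac\theta{72}.
$$
Consider the following random process, which is used only in the analysis. Initially each vertex is a cluster. While there are at least two clusters, take a cluster $A$ of least volume, choose a uniformly random edge of $\partial A$, and merge the clusters at its ends. Let $\calA$ be the family of clusters taken. The volumes of the successive members of $\calA$ containing a given vertex at least double. By Q2, every edge $g$ therefore satisfies
\begin{equation}
\label{eq:load}
\sum_{A\in\calA:\ g\in\partial A}\frac1{|\partial A|}\le2\Psi .
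\end{equation}

Fix a bond $C$. We follow a cut $Z$ through the process, starting from $Z=C$. When $A$ is taken and $|Z\cap\partial A|>\frac23|\partial A|$, we {\em flip} $A$, that is, we replace $Z$ by the symmetric difference $Z\oplus\partial A$. A flip lowers $|Z|$ by more than $|\partial A|/3$. After the possible flip, $\rho_A=|Z\cap\partial A|/|\partial A|$ is at most $2/3$, and then the random edge is chosen. The run {\em succeeds} if the chosen edge is never in the current $Z$.

In a successful run the final $Z$ avoids a spanning tree, so it is empty. Hence $C$ is the symmetric difference of the flipped boundaries. Their sizes add up to at most $3|C|$, and their union contains every intermediate $Z$. By \eqref{eq:load}, $\sum_A\rho_A\le6\Psi|C|$. Now compare the process with the one that always chooses uniformly from $\partial A\setminus Z$, and so always succeeds. The probabilities of a successful run in the two processes have ratio $\prod_A(1-\rho_A)\ge\prod_A2^{-3\rho_A}$. So the original process succeeds with probability at least $2^{-18\Psi|C|}\ge2^{-\theta|C|/4}$.

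Call two members of $\calA$ adjacent if their boundaries intersect. The connected components of the flipped family give disjoint cuts whose union is $C$. Since $C$ is a bond, one of these cuts equals $C$. Thus, in a successful run, $C$ is determined by a connected family $\calF\subseteq\calA$ with $\sum_{A\in\calF}|\partial A|\le3|C|$. It follows that
$$
\sum_C2^{-\theta|C|}\le\sum_C\Pr[\text{success for }C]\,2^{-3\theta|C|/4}\le\Exp[x_e],\qquad x_g:=\sum_{\calF}\prod_{A\in\calF}2^{-\theta|\partial A|/4},
$$
where $\calF$ ranges over the connected subfamilies of $\calA$ in which some boundary contains $g$.

We show that $x_g\le\xi:=\theta/16$ for all $g$, by induction on the largest allowed size of $\calF$. Remove from $\calF$ a member $A$ with $g\in\partial A$. The rest splits into connected families, which meet $\partial A$ in different edges. Hence
$$
x_g\le\sum_{A:\,g\in\partial A}2^{-\theta|\partial A|/4}(1+\xi)^{|\partial A|}\le\sum_{A:\,g\in\partial A}2^{-\theta|\partial A|/8}\le\sum_{A:\,g\in\partial A}\frac{\xi}{|\partial A|}\le\xi .
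$$
The third inequality holds because $|\partial A|\ge\lambda$ is large, and the last one is \eqref{eq:load}.
\end{proof}

A {\em block partition} of $H$ is a partition into at least two parts such that the boundary of each part is a bond. Equivalently, the parts are connected and the quotient graph has no cut vertex. For a partition $P$, let $b(P)=\prod_{A\in P}(1+|\partial A|)$.

\begin{lemma}
\label{lm:blocks}
For every edge $e$ of $H$, we have $\sum_Pb(P)2^{-\delta c(P)}\le1$, where $P$ ranges over the block partitions with $e\in\partial P$. Those with $c(P)\le4L$ can be listed in time $2^{O(L)}$.
\end{lemma}

\begin{proof}
We reveal the parts one at a time. We start with the part containing a fixed end of $e$. After that, we take the first edge from a revealed vertex to an unrevealed vertex, and reveal the part of the latter. Each new part $A$ is determined by a bond through a known edge. By Lemma~\ref{lm:bonds}, the numbers $2^{-\theta|\partial A|}$ of the possible choices add up to at most $1$. So the products $\prod_A2^{-\theta|\partial A|}$ add up to at most $1$ over any antichain of this search tree.

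Since $|\partial A|\ge\lambda$, we have $1+|\partial A|\le2^{\theta|\partial A|}$. Also $\delta c(P)\ge4\theta|\partial P|=2\theta\sum_A|\partial A|$. This proves the inequality. At each depth, only $2^{O(L)}$ nodes of the search tree have $\sum_A|\partial A|\le8L/w$. Their children can be taken from the list of cuts in Lemma~\ref{lm:pieces}.
\end{proof}

\subsection{Classifying the Edges}

Let $e$ be an edge of a piece $H$.
\begin{enumerate}
\item It is {\em weak} if it lies in a bond of $H$ that has weight at most $(1-2\delta)k$ and has a side without terminals.
\item It is {\em exposed} if it has an end in a connected cell $S\subseteq V(H)$ that contains a terminal.
\item It is {\em good} if it is neither weak nor exposed.
\end{enumerate}

\begin{lemma}
\label{lm:weak}
If at least $m/10$ edges are weak, then $R(G)\le2^{-L}$.
\end{lemma}

\begin{proof}
The bonds in the definition of weak edges are cuts of $G$. Each has at most $K$ edges and fails with probability at least $N^{-1+2\delta}$. By Lemma~\ref{lm:blocks}, an edge lies in at most $N^\delta$ of them. So the bonds meeting a given one cover at most $K^2N^\delta$ edges, and a maximal disjoint family has at least $m/(10K^2N^\delta)$ members. Hence $R(G)\le\exp(-LN^\delta/(10K^2))\le2^{-L}$.
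\end{proof}

The list of light cuts identifies the weak edges, and we stop if there are at least $m/10$ of them. The next lemma identifies the exposed edges. Its proof is in Appendix~\ref{app:proofs}.

\begin{lemma}
\label{lm:cover}
A vertex of a piece $H$ lies in at most $k^{O(1)}$ sets that are maximal among the connected cells contained in $H$. A family of $k^{O(1)}$ connected cells of $H$ through this vertex, which includes all of them, can be found in polynomial time.
\end{lemma}

\section{Graphs with a Good Edge}
\label{sec:good}

Let $e=uv$ be a good edge of a piece $H$. By Q3, each light bond of $H$ through $e$ has a side $S$ that is a cell. This side has no terminal, because $e$ is not exposed. Let $\calS$ contain one such side for each light bond through $e$. Since $e$ is not weak, every bond through $e$ has weight more than $(1-2\delta)k$.

We first describe the effect of identifying two vertices. Let $J$ be a connected subgraph of $H$, and let $x,y$ be two of its vertices. A partition $P$ of $J$ into connected parts is {\em essential} if it separates $x$ from $y$, and every edge of the quotient graph lies on a simple path between their parts.

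\begin{lemma}
\label{lm:merge}
There are integers $\beta(P)$ with $|\beta(P)|\le b(P)$, each computable in time $2^{O(|\partial P|)}$, such that the following holds. If $G'$ contains $J$, possibly with some vertices identified, then
\begin{equation}
\label{eq:merge}
R(G'/xy)-R(G')=\sum_{P\text{ essential}}\beta(P)2^{-c(P)}\Bigl(R\bigl((G'-\partial P)/xy\bigr)-R(G'-\partial P)\Bigr).
\end{equation}
Here all boundaries are taken in $J$.
\end{lemma}

\begin{proof}
Let $\chi$ be the indicator that the surviving edges of $J$ do not connect $x$ to $y$. Expand it as a multilinear polynomial, $\chi=\sum_F\beta_F\mathbf 1[\text{all edges of }F\text{ fail}]$. The number $\beta_F$ is an alternating sum of $2^{|F|}$ values of $\chi$. It is the top coefficient of the same indicator in the graph $Q$ obtained from $J$ by contracting all edges outside $F$, with loops kept. So it vanishes unless the indicator depends on every edge of $Q$. Also $\beta_\emptyset=0$. Hence $\beta_F\ne0$ only if $F=\partial P$ for an essential $P$, and we put $\beta(P)=\beta_{\partial P}$.

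The top coefficient is zero for a graph with a loop, and lies in $\{0,1\}$ for a graph with no edges. For a non-loop edge $g$, it is the difference of the top coefficients for $Q-g$ and $Q/g$. By induction, its absolute value is at most the number of forests of $Q$. A forest is specified by letting each vertex choose at most one incident edge, so this number is at most $b(P)$.

Finally, the indicators that $G'/xy$ and $G'$ remain connected agree whenever $\chi=0$. Multiply their difference by the expansion of $\chi$ and take expectations.
\end{proof}

If $P$ is essential, then its quotient together with a new edge $xy$ has no cut vertex. We use this in two ways.
\begin{enumerate}
\item[(a)] If $J=H$ and $xy$ is an edge $g$ of $H$, then $P$ is a block partition with $g\in\partial P$.
\item[(b)] If $J=H-S$ for some $S\in\calS$, and $x,y$ are neighbors of $S$, then $P\cup\{S\}$ is a block partition of $H$, since $S$ subdivides the new edge. This partition has at least three parts, has $e$ in its boundary, and has weight $c(\partial_JP)+c(S)$.
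\end{enumerate}

\topic{Expanding $R(G)$}
Apply \eqref{eq:merge} with $G'=G$, $J=H$ and $xy=e$. This writes $R(G)$ as $R(G/e)$ minus a sum over partitions. For a partition with two parts, $\beta(P)=1$. If it is light, its side $S\in\calS$ has no terminal, and so $R(G-\partial S)=0$. Its term is therefore
$$
\kappa_S\,R(G-S),\qquad\text{where }\kappa_S=2^{-c(S)}R(G[S]).
$$
These terms are too large to be corrections, so we expand them once more. Let $W\subseteq V(H)$ be the set of the at most $K$ neighbors of $S$. Let $G^S$ be $G$ with all of $S\cup W$ identified. Then
\begin{equation}
\label{eq:second}
R(G-S)=R(G/e)+\bigl[R(G^S)-R(G/e)\bigr]-\bigl[R(G^S)-R(G-S)\bigr].
\end{equation}
We pass from $G/e$ to $G^S$ by contracting, one at a time, the at most $9Ks$ edges that touch $S$. We pass from $G-S$ to $G^S$ by identifying the vertices of $W$ one at a time. So both brackets are telescoping sums of differences of the form \eqref{eq:merge}. The first falls under (a), and the second under (b).

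Note that $\kappa_S=\nu(\{S,\{z\}\})$ in the graph obtained from $H$ by identifying $V(H)\setminus S$ to one vertex $z$. This graph is $\lambda$-edge-connected and has at most $10Ks$ vertices.

\begin{algorithm}[h]
\caption{Reducing at a good edge $e$}
\label{alg:good}
Expand $R(G/e)-R(G)$ by \eqref{eq:merge}.\\
For each $S\in\calS$, replace $\kappa_S$ by an estimate $\tilde\kappa_S\in[0,2^{-c(S)}]$ with error at most $2^{-3L}$, using Lemma~\ref{lm:high} with $y=4L$.\\
Substitute \eqref{eq:second} for each $R(G-S)$, and expand both brackets by \eqref{eq:merge}.\\
Output $G_0=G/e$ with $a_0=1-\sum_S\tilde\kappa_S$. Output those other terms whose block partition, as given by (a) or (b), has weight at most $4L$.
\end{algorithm}

\topic{Analysis}
By Lemma~\ref{lm:blocks}, the block partitions through any fixed edge satisfy
\begin{equation}
\label{eq:tail}
\sum_{c(P)\ge y}b(P)2^{-c(P)}\le2^{-(1-\delta)y},\qquad\sum_P\bigl(b(P)2^{-c(P)}\bigr)^{1/2}\le1 .
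\end{equation}
In particular $\sum_{S\in\calS}2^{-c(S)}\le N^{-1+3\delta}$, so $0\le a_0\le1$. The other terms are of two kinds.
\begin{enumerate}
\item Terms left over from line 1, and terms from the second bracket. Each coefficient is at most $b(P)2^{-c(P)}$ in absolute value, for a block partition $P$ through $e$ that is not light or has at least three parts. Each $P$ occurs at most $4K+2$ times. In both cases $c(P)\ge(1+8\delta)k$. Indeed, with three or more parts, the parts of $u$ and $v$ give two bonds through $e$, and so
$$
2c(P)=\sum_{A\in P}c(A)\ge2(1-2\delta)k+w\lambda\ge2(1+8\delta)k .
$$
These coefficients have total absolute value at most $(4K+2)N^{-1-6\delta}$.
\item Terms from the first bracket. There are two for each $S\in\calS$, each edge $g$ touching $S$, and each block partition $P$ through $g$. The coefficient is at most $2^{-c(S)}b(P)2^{-c(P)}$ in absolute value, and $c(P)\ge w\lambda\ge20\delta k$. The total is at most $N^{-1+3\delta}\cdot18Ks\cdot N^{-19\delta}$.
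\end{enumerate}
The sum of the two totals is at most $N^{-1-\delta}$. By \eqref{eq:tail}, the square roots of the absolute values add up to at most $4K+2+18Ks\le N$. This proves P2.

The terms omitted in line 4 contribute at most $N2^{-3L}$, again by \eqref{eq:tail}. Since $|\calS|\le N^{2\delta}$, line 2 causes an error of at most $N2^{-3L}$. This proves P1. The edge $e$ is missing from every graph in the output, and no probability changes, so P3 holds. We generate only the terms that are output, using Lemmas~\ref{lm:blocks} and~\ref{lm:merge}.

\begin{theorem}
\label{thm:good}
If there is a good edge, a reduction of $G$ can be computed in time $2^{O(L)}$.
\end{theorem}

\section{Graphs without a Good Edge}
\label{sec:module}

Now suppose that we have not stopped and that there is no good edge. By Q1 and Lemma~\ref{lm:weak}, at least $0.8m$ edges are exposed.

\subsection{Finding a Module}

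For an induced subgraph $B$, a {\em port} is a vertex of $B$ with a neighbor outside $B$. Let
$$
z_B=\sum_D2^{-c(D)},
$$
where $D$ ranges over the nonempty subsets of $V(B)$ that contain no port and have $c(D)\le4k$.

\begin{lemma}
\label{lm:module}
In time $2^{O(L)}$, either we can stop, or we find a $\lambda$-edge-connected induced subgraph $B$ with the following properties.
\begin{enumerate}
\item[M1.] $\vol(B)\le9Ks$. Also, $B$ has at least $s/k^{O(1)}$ edges, and at most a quarter of them are used.
\item[M2.] $B$ has at least one and at most $k^{O(1)}$ ports.
\item[M3.] $z_B\le k^2s/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:cover} to each terminal. This gives $\ell\le k^{O(1)}m/s$ cells, whose union contains an end of every exposed edge. If two cells $S,S'$ intersect, then by \eqref{eq:uncross} one of $S\setminus S'$ and $S'\setminus S$ is a cell. We replace $S$ by the former or $S'$ by the latter. Repeating this makes the cells disjoint and preserves their union.

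Next, split the subgraphs induced by the cells along cuts with fewer than $\lambda$ edges, for as long as possible. Call the $r$ resulting subgraphs {\em modules}. They satisfy $\sum_B|\partial_GB|\le4K\ell+2\lambda r$. If $r\ge K\ell+m/s$, we stop by Lemma~\ref{lm:stop}. Otherwise there is a constant $a$ such that both $r$ and $\sum_B|\partial_GB|$ are at most $k^am/s$. In particular, at least $0.7m$ edges lie inside modules.

We discard three kinds of modules. Those with fewer than $s/k^{a+1}$ edges contain at most $m/k$ edges in total. Those with $|\partial_GB|>k^{a+2}$ contain at most $9Ks\cdot m/(sk^2)=O(m/k)$. Those in which more than a quarter of the edges are used contain at most $m/25$. The remaining modules satisfy M1 and M2. They contain at least $m/2$ edges, so there are at least $m/(18Ks)$ of them. We compute each $z_B$ by Lemma~\ref{lm:high}, and we stop if no module satisfies M3.

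To justify this, suppose that $R(G)>2^{-L}$. Let $u_B$ be the probability that the surviving edges of $B$ leave a component without a port. These events are independent, and each of them disconnects $G$. Hence $\sum_Bu_B\le L$, and some module has $u_B\le18Ks/N$. Now $z_B$ is at most the expected number of nonempty unions of port-free components of $B$. A light partition of $B$ has $O(1)$ parts. Therefore Lemma~\ref{lm:high} gives
$$
z_B\le O(u_B)+\sum_{c(P)>2k}2^{|P|}2^{-c(P)}\le O(ks/N)+2N^{-3/2}\le k^2s/N.\qedhere
$$
\end{proof}

Fix this module $B$, and let $T$ be its set of ports. From now on, boundaries are taken in $B$. We {\em reserve} $h=\lambda/4$ edge-disjoint spanning trees of $B$. They contain at most half of its edges. So the set $E'$ of unused, unreserved edges of $B$ has size at least $s/k^{O(1)}$.

A light partition has $O(1)$ parts, and there is a reserved tree in whose depth-first order each part is a union of $O(1)$ intervals. Consequently,
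\begin{equation}
\label{eq:trace}
\text{the light partitions induce at most }(k+|W|)^{O(1)}\text{ partitions of any }W\subseteq V(B).
\end{equation}
Let $\Pi$ be the set of partitions of $T$ induced by light partitions. Put $d=|\Pi|$ and $M=202d^2k^2$. Both are at most $k^{O(1)}$.

\subsection{Choosing the Edges to Change}

We want $M$ edges of which two rarely lie in the same failed cut. Call a nonempty proper subset $S$ of $V(B)$ {\em light} if its cut is light. The next lemma is the key step. It shows that M3, which concerns only sets without ports, controls all light sets apart from a nearly linear number.

\begin{lemma}
\label{lm:except}
In time $2^{O(L)}$ we can find a family $\calE$ of at most $k^{O(1)}s$ light sets such that
$$
\sum_{S\text{ light},\ S\notin\calE}2^{-c(S)}\le k^{O(1)}s^{3/2}/N .
$$
\end{lemma}

\begin{proof}
Group the light sets $S$ into classes according to $S\cap T$ and $|S|$. By \eqref{eq:trace}, there are at most $k^{O(1)}s$ classes. Let $\calE$ contain one set of least cut weight from each class.

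Let $S\ne S'$ belong to the same class. Then $D=S\setminus S'$ and $D'=S'\setminus S$ are both nonempty, and they contain no port. Let $I$ be the set of edges between $S\cap S'$ and $V(B)\setminus(S\cup S')$. We have
$$
c(S)+c(S')=c(D)+c(D')+2c(I).
$$
In particular, $D$ and $D'$ occur in the sum defining $z_B$. We bound the sum $\Sigma$ of $2^{-c(S)-c(S')}$ over all such ordered pairs, in two cases.
\begin{enumerate}
\item $|I|\ge\lambda/2$. The pair contributes at most $2^{-w\lambda}z_B^2\le N^{-20\delta}z_B^2$. By Lemma~\ref{lm:high}, the number of light sets is at most $\lambda(10Ks)^{3200/w}$, which is at most $N^\delta$ since $\eta$ is small. So these pairs contribute at most $z_B^2$ in total.
\item $|I|<\lambda/2$. Fix $D$ and $D'$, and let $Q=\partial D\cup\partial D'$. Then $1\le|Q|\le2K$ and $\partial S\setminus Q=I$. Suppose that two candidates $S_1,S_2$ for $S$ agree on all ends of edges of $Q$. Then $\partial(S_1\oplus S_2)$ has fewer than $\lambda$ edges and $S_1\oplus S_2\neq V(B)$, so $S_1=S_2$. By \eqref{eq:trace}, there are only $k^{O(1)}$ candidates. Each determines $S'=(S\setminus D)\cup D'$. So these pairs contribute at most $k^{O(1)}z_B^2$.
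\end{enumerate}
Let $t_i$ be the sum of $2^{-c(S)}$ over the members of the $i$th class outside $\calE$. For each $S$ in this class, the sum of $2^{-c(S')}$ over the other members is at least $t_i$. Hence $\sum_it_i^2\le\Sigma\le k^{O(1)}z_B^2$. By the Cauchy--Schwarz inequality, $\sum_it_i\le k^{O(1)}\sqrt s\,z_B$. The lemma follows from M3.
\end{proof}

\begin{lemma}
\label{lm:pool}
In time $2^{O(L)}$ we can find a set $Y\subseteq E'$ of $M$ edges such that
$$
\Gamma:=\sum_{S\subseteq V(B)}\binom{|\partial S\cap Y|}2\,2^{-c(\partial S\setminus Y)}\le\frac{k^{O(1)}}{N\sqrt s}.
$$
\end{lemma}

\begin{proof}
Let $\calL$ be the family of nonempty proper subsets $S$ for which the reserved edges in $\partial S$ have weight at most $2k$. Apply Lemma~\ref{lm:high} to the union of the reserved trees. It lists $\calL$, and shows that the sets outside $\calL$ contribute at most $M^2N^{-3/2}$ to $\Gamma$, whatever $Y$ is.

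Draw $y_1,\ldots,y_M$ independently and uniformly from $E'$. Let $n_S$ be the number of indices $i$ with $y_i\in\partial S$, and define
$$
X=\sum_{S\in\calL\setminus\calE}\binom{n_S}28^{n_S}2^{-c(S)},\qquad X'=\sum_{S\in\calE}\binom{n_S}2+\#\{i<j:y_i=y_j\}.
$$
If $X'=0$, the edges are distinct and $\Gamma\le X+M^2N^{-3/2}$, since each edge has weight at most $3$. We have $\Exp[X']\le M^2(|\calE|K^2/|E'|^2+1/|E'|)\le k^{O(1)}/s<1/2$.

With $\sigma=|\partial S\cap E'|/|E'|$, we have
$$
\Exp\Bigl[\binom{n_S}28^{n_S}\Bigr]=\binom M2(8\sigma)^2(1+7\sigma)^{M-2}\le32M^2\sigma^2\exp(7M\sigma).
$$
If $S$ is light, then $\sigma\le k^{O(1)}/s$. By Lemma~\ref{lm:except}, the light sets contribute at most $k^{O(1)}/(N\sqrt s)$ to $\Exp[X]$. For the other sets we use $\sigma\le c(S)/(w|E'|)$, which gives $\exp(7M\sigma)\le2^{c(S)/8}$. By item 1 of Lemma~\ref{lm:high}, they contribute at most
$$
32M^2\sum_{c(S)>2k}2^{-7c(S)/8}\le64M^2N^{-5/4}.
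$$
Thus $x_0:=\Exp[X]+N^{-2}\le k^{O(1)}/(N\sqrt s)$.

The variable $X'+X/(2x_0)$ has expectation less than $1$. Its conditional expectation given $y_1,\ldots,y_i$ is an explicit sum over $\calL$. By the method of conditional expectations, we find an outcome with $X'=0$ and $X<2x_0$.
\end{proof}

\subsection{Shrinking the Module}

Let $x$ be a vector of failure probabilities for $B$ that agrees with $q$ outside $Y$. For a partition $\pi$ of $T$, let $\Phi(x)[\pi]$ be the probability that every component of the surviving edges of $B$ contains a port, and that the components induce $\pi$ on $T$. Let $G_\pi$ be obtained from $G$ by deleting the edges and the non-port vertices of $B$, and identifying the ports according to $\pi$. If $G^x$ denotes $G$ with the probabilities $x$ on $B$, then
\begin{equation}
\label{eq:module}
R(G^x)=\sum_\pi\Phi(x)[\pi]\,R(G_\pi).
\end{equation}
The reserved trees keep their probabilities. So Lemma~\ref{lm:high}, with $y=4L$, gives an estimate $\tilde\Phi(x)$ with $\|\tilde\Phi(x)-\Phi(x)\|_1\le2^{-3L}$ and $\sum_\pi|\tilde\Phi(x)[\pi]|^{1/2}\le2$.

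The map $\Phi$ is multilinear. We write $\Phi_e$ and $\Phi_{ee'}$ for its partial derivatives. Thus $\Phi_e(q)$ is the difference of the values of $\Phi$ with $q_e$ replaced by $1$ and by $0$. The following rounding lemma is proved in Appendix~\ref{app:proofs}.

\begin{lemma}
\label{lm:round}
Given vectors $v_e\in\mathbb Q^d$ for $e\in Y$, we can find in polynomial time a vector $x\in[0,1]^Y$ and a set $Y_0\subseteq Y$ of at most $M/101$ edges such that $\sum_{e\in Y}(x_e-q_e)v_e=0$, $\ x_e\in\{0,1\}$ for $e\notin Y_0$, and $|x_e-q_e|\le1/k^2$ for $e\in Y_0$.
\end{lemma}

\begin{algorithm}[h]
\caption{Reducing at a module $B$}
\label{alg:module}
For $e\in Y$, estimate $\Phi_e(q)$ by a difference of two values of $\tilde\Phi$. Let $v_e$ be the restriction of the estimate to $\Pi$.\\
Find $x$ and $Y_0$ by Lemma~\ref{lm:round}. For $e\in Y_0$, round $x_e$ to the nearest multiple of $N^{-2}$.\\
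Obtain $G_0$ from $G^x$ by contracting the edges with $x_e=0$ and deleting those with $x_e=1$.\\
Output $G_0$ with $a_0=1$, and each $G_\pi$ whose coefficient $\tilde\Phi(q)[\pi]-\tilde\Phi(x)[\pi]$ is nonzero.
\end{algorithm}

\topic{Analysis}
We first bound the second derivatives. Let $e,e'\in Y$ be distinct. If the ends of $e$, or the ends of $e'$, are connected by surviving edges of $B-Y$, then that edge has no effect on the components, and the mixed difference vanishes. Otherwise both edges join different components of the surviving edges of $B-Y$. Any two non-loop edges form a bipartite graph, so some union $S$ of these components has $e,e'\in\partial S$. By a union bound,
$$
\|\Phi_{ee'}\|_1\le4\sum_{S:\ e,e'\in\partial S}2^{-c(\partial S\setminus Y)}
$$
at every point of the segment between $q$ and $x$. Taylor's theorem gives
$$
\Bigl\|\Phi(x)-\Phi(q)-\sum_{e\in Y}(x_e-q_e)\Phi_e(q)\Bigr\|_1\le4\Gamma .
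$$

Next we bound the linear term. On the coordinates in $\Pi$ it vanishes, apart from the errors made in lines 1 and 2. These amount to $O(MN^{-2})$. Outside $\Pi$, the vector $\Phi(q)$ has mass at most $N^{-3/2}$, by Lemma~\ref{lm:high}. Since $q_e$ is bounded away from $0$ and $1$, we have $|\Phi_e(q)[\pi]|=O(\Phi(q)[\pi])$. So these coordinates contribute $O(MN^{-3/2})$. Using Lemma~\ref{lm:pool} and $s\ge N^\eta/2$, we conclude that
$$
\|\tilde\Phi(q)-\tilde\Phi(x)\|_1\le4\Gamma+O(MN^{-3/2})\le N^{-1-\eta/3}.
$$
The square roots of the absolute values of the coefficients of the $G_\pi$ add up to at most $4$. This proves P2. P1 follows from \eqref{eq:module}, applied to $q$ and to $x$. In $G_0$, at least $100M/101$ edges have disappeared. The probabilities have changed on at most $M/101$ remaining edges, all unused, and by at most $2/k^2$ each. So P3 holds.

\begin{theorem}
\label{thm:module}
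If there is no good edge, a reduction of $G$ can be computed in time $2^{O(L)}$.
\end{theorem}

\section{Reliability and Unreliability}
\label{sec:final}

\topic{Estimating $R(G)$}
Given a graph with $q_e\in[1/4,p]$ and an error $\e$, let $L=4\lceil\log((m+1)/\e)\rceil$. We flag all edges as unused and call $\mathsf{Est}(G,1)$. The value of $L$ stays fixed during the recursion.

\begin{algorithm}[h]
\caption{$\mathsf{Est}(G,a)$, estimating $a\cdot R(G)$}
\label{alg:est}
If $|a|<2^{-L/\gamma}$ or $G$ is disconnected, return $0$.\\
If $G$ has fewer than $2^{k_0}L$ edges, compute $aR(G)$ by brute force and return it.\\
Compute a reduction $(a_i,G_i)$ of $G$. In each $G_i$ whose level is lower than that of $G$, flag all edges as unused.\\
Return $\sum_i\mathsf{Est}(G_i,a\,a_i)$.
\end{algorithm}

\topic{Analysis}
We first check the assumptions of the previous sections. A branch enters level $k$ with fewer than $2NL$ edges, none of them used. It keeps at least $NL$ edges while it stays on this level. By P3, at most $NL/100$ of its edges are used at any time on this level. Also by P3, the probability of an edge changes at most once per level. Its total change is at most $\sum_{k\ge k_0}2/k^2\le\min\{1/8,(1-p)/2\}$. So Theorems~\ref{thm:good} and~\ref{thm:module} apply throughout.

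\begin{lemma}
\label{lm:tree}
The arguments $a$ of the calls in any antichain of the recursion tree satisfy $\sum|a|^{1-\gamma}\le2^{L/4}$.
\end{lemma}

\begin{proof}
By H\"older's inequality, P2 and $\eta=20\gamma$, a reduction on level $k$ satisfies
$$
\sum_{i\ge1}|a_i|^{1-\gamma}\le\Bigl(\sum_{i\ge1}|a_i|\Bigr)^{1-2\gamma}\Bigl(\sum_{i\ge1}|a_i|^{1/2}\Bigr)^{2\gamma}\le N^{-(1+\eta/3)(1-2\gamma)+2\gamma}\le N^{-1-\gamma}.
$$
So passing from a call to its children multiplies its contribution by at most $1+2^{-(1+\gamma)k}$. The number of edges strictly decreases along a branch, and exactly $2^kL$ edge counts belong to level $k$. By induction on the number of edges, the sum is at most
$$
\prod_{k\ge k_0}\bigl(1+2^{-(1+\gamma)k}\bigr)^{2^kL}\le\exp\Bigl(L\sum_{k\ge k_0}2^{-\gamma k}\Bigr)\le2^{L/4}.\qedhere
$$
\end{proof}

The calls with $|a|<2^{-L/\gamma}$ form an antichain, and each has $|a|\le2^{-L}|a|^{1-\gamma}$. Together they cause an error of at most $2^{-3L/4}$. A reduction causes an error of at most $2^{-L}|a|\le2^{-L}|a|^{1-\gamma}$, so the reductions at any one depth also cause an error of at most $2^{-3L/4}$. Reductions occur at no more than $m$ depths. The total error is at most $(m+1)2^{-3L/4}\le\e$.

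At each depth, at most $2^{L/4+L/\gamma}$ calls pass line 1. Each takes time $2^{O(L)}$ and has $2^{O(L)}$ children. Every probability that occurs is an input probability or a dyadic rational with $O(L)$ bits. So all coefficients have polynomial length, and we can use exact arithmetic. Weights are compared with thresholds through the rational numbers $2^{-c(F)}$. The total time is $2^{O(L)}=(m/\e)^{O(1)}$.

\begin{theorem}
\label{thm:add}
For every constant $p<1$, there is a deterministic algorithm that, given a graph $G$ with failure probabilities at most $p$ and $\e\in(0,1)$, computes $R(G)$ within additive error $\e$ in time $\poly(|G|,1/\e)$.
\end{theorem}

\topic{Estimating $U(G)$}
We may assume that $G$ is connected, that $n\ge2$, and that $q_e\in[1/4,p]$. Let $\Lambda$ be the edge connectivity. If $\Lambda\ge C\log n$, we use Theorem~\ref{thm:high}. Otherwise $U(G)\ge4^{-\Lambda}\ge n^{-2C}$, and we use Theorem~\ref{thm:add} with additive error $\e n^{-2C}$.

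\begin{theorem}
\label{thm:main}
For every constant $p<1$, there is a deterministic FPTAS for the all-terminal unreliability of arbitrary graphs whose edges fail independently with probabilities at most $p$.
\end{theorem}

\topic{Remark}
For a connected graph, we can run Theorem~\ref{thm:add} with errors $2^{-1},2^{-2},\ldots$, until the estimate exceeds $3/\e$ times the current error. This gives $R(G)$ within relative error $\e$ in time $\poly(|G|,1/\e,1/R(G))$.

\section{Conclusion}

Two questions remain. The first is whether there is an FPTAS for $U(G)$ whose exponent does not depend on $p$. We use the bound $q_e\le p$ to ensure that a cut of small weight has few edges. Without it, every vertex of a module could be a port. The second is whether $R(G)$ has an FPTAS when it is exponentially small, which would derandomize the result of Guo and Jerrum~\cite{gj}.

\appendix

\section{Missing Proofs}
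\label{app:proofs}

\subsection{Maximal Cells}

\begin{proof}[Proof of Lemma~\ref{lm:cover}]
Let $\tau$ be the given vertex, and assume that $H$ has at least two vertices. For nonempty $X\subseteq V(H)$, let $\cl(X)$ be the largest minimizer of $f$ among the sets between $X$ and $V(H)$. It exists by \eqref{eq:uncross}, and a minimum cut computation finds it. Every strictly larger subset of $V(H)$ has a larger value of $f$. If $X$ is connected, so is $\cl(X)$, since removing a component that avoids $X$ would lower $f$.

Let $S$ be a maximal connected cell of $H$ containing $\tau$, and let $X\subseteq S$ be nonempty and connected. Then $f(\cl(X))\le f(S)\le4K$. Since $f(S\cap\cl(X))\ge f(\cl(X))$, inequality \eqref{eq:uncross} gives $f(S\cup\cl(X))\le f(S)$. By maximality, $\cl(X)\subseteq S$.

Among $\lambda/2$ disjoint spanning trees of $H$, one has at most $\alpha=8K/\lambda=O(1)$ edges in $\partial_HS$. We use this tree to rebuild $S$, starting from $X=\cl(\{\tau\})$. To {\em grow along} an edge of $\partial_HX$ with outer end $v$ means to replace $X$ by $\cl(X\cup\{v\})$. While $X\ne S$, we do the following.
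\begin{enumerate}
\item If $\partial_HX$ has a tree edge that has not been rejected, take the first one. If its outer end is in $S$, grow along it. Otherwise {\em reject} it.
\item If all tree edges of $\partial_HX$ have been rejected, {\em jump}: grow along some edge from $X$ to $S\setminus X$.
\end{enumerate}
Each growth raises the integer $f(X)$, so there are at most $4K$ of them. There are at most $\alpha$ rejections. The tree induces at most $\alpha+1$ components on $S$. Just before a jump, $X$ is a union of these components, and the jump enters a new one. So there are at most $\alpha$ jumps.

The run is determined by the tree, the number of steps, the times of the rejections and jumps, and the edge chosen at each jump, for which there are at most $4K$ options. This leaves $k^{O(1)}$ possibilities. We simulate all of them, and keep the outputs that are cells.
\end{proof}

\subsection{Rounding}

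\begin{proof}[Proof of Lemma~\ref{lm:round}]
We use approximate barycentric spanners~\cite{ak}. Given finitely many vectors in $\mathbb Q^d$, one can find in polynomial time at most $d$ of them, such that every given vector is a linear combination of these with coefficients in $[-2,2]$.

Let $r=2dk^2$. For $i=1,\ldots,r$, remove from the remaining edges of $Y$ a set $C_i$ whose vectors form such a spanner for the remaining vectors. Put $Y_0=\bigcup_iC_i$ and $Y_1=Y\setminus Y_0$. Then $|Y_0|\le dr=M/101$. Each $v_e$ with $e\in Y_1$ has a representation in every $C_i$ with coefficients in $[-2,2]$.

The polytope $\{x\in[0,1]^{Y_1}:\sum_{e\in Y_1}(x_e-q_e)v_e=0\}$ contains $q$. Find one of its vertices. It has at most $d$ fractional coordinates, and we set these to $0$. Now $\Delta=\sum_{e\in Y_1}(x_e-q_e)v_e$ is a combination of at most $d$ vectors of $Y_1$, with coefficients in $[-1,1]$. Hence, for each $i$, we can write $-\Delta/r=\sum_{e\in C_i}t_ev_e$ with $|t_e|\le2d/r=1/k^2$. Setting $x_e=q_e+t_e$ for $e\in Y_0$ completes the proof.
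\end{proof}

\end{document}
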